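\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\ee}{{\rm e}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\CA}{{\cal A}}
\newcommand{\CB}{{\cal B}}
\newcommand{\CF}{{\cal F}}
\newcommand{\CG}{{\cal G}}
\newcommand{\CJ}{{\cal J}}
\newcommand{\CK}{{\cal K}}
\newcommand{\CN}{{\cal N}}
\newcommand{\CS}{{\cal S}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ \ }

\begin{document}

\title{{\bf GAUSSIAN BOUNDS FOR GEODESIC FLOWS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The paper establishes a Varopoulos-Carne bound for the geodesic flow
of any complete manifold with pinched negative curvature and bounded derivatives
of the curvature and, more generally, for uniformly hyperbolic geodesic flows.
No symmetry and no condition on the volume or the injectivity radius is assumed.
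The Liouville measure of the geodesics that cover a distance $D$ in time $t$ is
suppressed by the factor $\ee^{-cD^2/t}$, as for the Brownian motion. In
particular, almost every geodesic escapes sublinearly if the volume grows
subexponentially, and not faster than $\sqrt{t\ln t}$ if it grows polynomially.
The bound follows from a comparison of the forward and backward Jacobians of a
weakly driven flow.
\end{abstract}

\section{Introduction}

Geodesic motion in negative curvature is the classical example of a
deterministic dynamics that looks random. On a non-compact manifold, a typical
geodesic is expected to wander at large scales like a Brownian path. In constant
curvature this analogy, which goes back to Hopf \cite{Hopf}, was developed by
Sullivan \cite{Sul81,Sul87} into a precise correspondence. The reason for it is
algebraic: averaging over geodesics of a given length is a function of the
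Laplacian.

The basic long-range estimate on the probabilistic side is the
{\bf Varopoulos-Carne bound}, proven for reversible Markov chains in
\cite{Var,Carne}. Its version for the heat kernel $p_t$ of a complete manifold
reads \cite{Dav,Grig94}
\begin{equation}
\int_A\int_B p_t(x,y)\,dx\,dy\ \leq\ \sqrt{|A|\,|B|}\
\exp\Big(-\lambda_0t-\frac{d(A,B)^2}{4t}\Big),
\label{heat}
\end{equation}
where $|\cdot|$ is the volume and $\lambda_0$ the bottom of the spectrum of
$-\Delta$. Estimates of this type limit the rate of escape in terms of the
volume growth alone \cite{Grig99}. On groups and on covering manifolds, they
show that positive speed is equivalent to positive entropy \cite{Var,Kaim}.
Lyons and Zheng \cite{LZ} wrote the displacement of a symmetric diffusion as a
combination of a forward and a backward martingale. Takeda \cite{Tak} and Peyre
\cite{Peyre} derived Gaussian bounds in this way. Mathieu \cite{Mat} extended
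the bound to a class of non-reversible chains.

In variable curvature the link with the Laplacian is lost. On a closed surface
of non-constant negative curvature, geodesics and Brownian paths even select
mutually singular measures at infinity \cite{Katok}. The available results on
the displacement of geodesics rest on a compact quotient and on symbolic
dynamics. They include limit theorems for abelian covers \cite{Rat,KS},
amenability criteria for group extensions \cite{Stad,DS} and, recently, an
invariance principle for covers with a hyperbolic deck group \cite{AS}. Paulin,
Pollicott and Schapira \cite{PPS} developed a theory of Gibbs measures without
compactness, which gives recurrence criteria in terms of Poincar\'e series. None
of these works limits the displacement on a general manifold. One may ask, for
example, whether an aperiodic arrangement of handles on a plane, with pinched
negative curvature, can make a positive fraction of geodesics travel
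ballistically, or faster than diffusively by a power of time. We have not found
an answer in the literature.

The present paper shows that this is impossible, by proving the analogue of
(\ref{heat}). For the geodesic flow $\phi_t$, the Liouville measure $\mu$ and
the base point projection $\pi$,
\[
\mu\{v:\ \pi v\in A,\ \pi\phi_tv\in B\}\ \leq\ C\sqrt{|A|\,|B|}\
\exp\Big(-c\,\lambda_0t-c\,\frac{d(A,B)^2}{t}\Big),
\]
with constants that depend only on local bounds on the geometry
(Proposition 4).

The proof combines two ideas. The first is to perturb the flow and to pair each
geodesic segment with the perturbed orbit that has the same end points. The
pairing has a Jacobian whose average is one. Computed from the two ends of the
segment, the Jacobians differ by the phase-space contraction of the perturbed
flow. These are versions, with fixed end points, of the Jarzynski equality
\cite{Jarz} and of the transient fluctuation relation \cite{ES}. For the
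derivation of such identities by a change of variables and a comparison with the
time-reversed dynamics, see \cite{ES} and Sects.\,7 and 8 of \cite{CG}. The
second idea is to use opposite perturbations at the two ends. The first-order
term of the Jacobian, which we cannot compute, then cancels. This imitates the
forward-backward argument of \cite{LZ,Tak,Peyre}, with Jacobians in the role of
exponential martingales.

In Sect.\,\ref{sec:flow}, we list the assumptions and give examples.
Sect.\,\ref{sec:driven} constructs the perturbed orbits, and
Sect.\,\ref{sec:tangent} studies the linearized dynamics along them. The two
Jacobians are compared in Sect.\,\ref{sec:fb}. This leads in
Sect.\,\ref{sec:exp} to an exponential estimate, from which the Gaussian bound
is deduced in Sect.\,\ref{sec:gauss}. Sect.\,\ref{sec:special} draws the
consequences for escape rates, covers and closed manifolds, and
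Sect.\,\ref{sec:concl} indicates what remains open. The proofs of three lemmas
are placed in Appendices.

\section{Geodesic flow}
\label{sec:flow}

Let $M$ be a complete connected smooth Riemannian manifold of dimension
$n=m+1\geq2$. We equip its unit tangent bundle $\pi:SM\to M$ with the Sasaki
metric and denote by $X$ the generator of the geodesic flow $\phi_t$. The
{\bf Liouville measure} is $\mu=dx\otimes\sigma_x$, where $\sigma_x$ is the
uniform probability on $S_xM$. It is preserved by $\phi_t$ and by the flip
$\iota v=-v$. We assume throughout:
\begin{itemize}
\item[(H1)] The curvature tensor and its covariant derivatives are bounded.
\item[(H2)] $M$ has no conjugate points.
\item[(H3)] There are $a,C_0>0$ such that every Jacobi field $J$ orthogonal to a
unit speed geodesic, with $J(0)=0$, satisfies
\[
\|J\|(\sigma)\ \leq\ C_0\,\ee^{-a(\tau-\sigma)}\,\|J\|(\tau)
\qquad{\rm for}\quad 0\leq\sigma\leq\tau\,,
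\]
where $\|J\|^2=|J|^2+|J'|^2$.
\end{itemize}
The positive constants $c,C,\dots$, as well as those implicit in $O(\cdot)$,
depend only on $n$, $a$, $C_0$ and finitely many of the bounds in (H1), unless
stated otherwise.

We shall need a standard consequence of (H1) and (H2) \cite{Green,Eb}. If the
sectional curvature is at least $-b^2$ and $Y_0$ is the matrix solution of the
Jacobi equation with $Y_0(0)=0$, $Y_0'(0)=1$, then $S_0=Y_0'Y_0^{-1}$ is
symmetric and
\begin{equation}
|S_0(\tau)|\ \leq\ b\coth(b\tau)\,.
\label{ric0}
\end{equation}

\head{Example 1.} Pinched negative curvature

\noindent Suppose that (H1) holds and that the sectional curvature is at most
$-a^2$. Then (H2) holds, and the Rauch comparison gives $|J|'\geq a|J|$. By
(\ref{ric0}), $\|J\|$ is comparable to $|J|$ for $\tau\geq1$. For $\tau\leq1$ it
is comparable to $|J'(0)|$. Hence (H3) holds.

\head{Example 2.} Covers of closed Anosov manifolds

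\noindent Let $M$ be any Riemannian cover, not necessarily regular, of a closed
manifold with Anosov geodesic flow. Some positive curvature is allowed. There
are no conjugate points, and the vertical bundle is transverse to the weak
stable one \cite{Kling}, uniformly by compactness. The unstable component of the
data of $J$ is therefore comparable to $\|J\|$ at all positive times, which
gives (H3).

\head{Example 3.} One-sheeted hyperboloid

\noindent This surface of revolution has negative curvature and quadratic volume
growth. It satisfies (H1) and (H2) but not (H3). By Clairaut's relation, almost
every geodesic escapes with asymptotic speed one. Thus the results below fail
without uniform hyperbolicity.

\section{Driven flow}
\label{sec:driven}

For a smooth vector field $V$ on $SM$, let $[V](x)$ be the supremum of $|V|$,
$|\nabla V|$ and $|\nabla^2V|$ over the unit vectors based within distance 1
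from $x$. The same notation will be used for vector fields and 1-forms on $M$.
We assume that
\begin{equation}
\sup\,[V]\ \leq\ \epsilon_0
\label{small}
\end{equation}
for a small constant $\epsilon_0$, and we call the flow of $X+sV$, with
$|s|\leq1$, the {\bf driven flow}.

Fix $t>0$ and $v\in SM$. Let $\gamma(\tau)=\pi\phi_\tau v$, and set
\[
\epsilon(\tau)=[V](\gamma(\tau))\,,\qquad
\CN^2=\int_0^t\epsilon(\tau)^2\,d\tau\,.
\]
A parallel orthonormal frame $e_1,\dots,e_m$ normal to $\gamma$ defines the
Fermi coordinates $\Phi(\tau,w)=\exp_{\gamma(\tau)}(w^ie_i(\tau))$. For
$z=(w,p)\in\mathbb R^{2m}$, let $\chi(\tau,z)$ be the unit vector in the
direction of $\partial_\tau\Phi+p^i\partial_{w^i}\Phi$, so that
$\chi(\tau,0)=\phi_\tau v$.

By (H1), there is $r_0\leq1$ such that $\chi$ is a local diffeomorphism on
$\mathbb R\times\{|z|<r_0\}$. The pulled-back metric is uniformly equivalent to
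the Euclidean one and has bounded derivatives. Indeed, the coordinate fields of
$\Phi$ are Jacobi fields along the normal geodesics, and their derivatives solve
linear equations with coefficients built from the derivatives of the curvature,
see e.g.\ \cite{GS}. We always work in the domain of $\chi$, so that $\chi$ need
not be injective.

In these coordinates, $X^\tau=1$ at $z=0$. For small $r_0$ and $\epsilon_0$ we
have $X^\tau+sV^\tau\geq1/2$, and the driven orbits are the graphs of the
solutions of
\begin{equation}
\frac{dz}{d\tau}\ =\ f_s(\tau,z)\ \equiv\ \frac{X^z+sV^z}{X^\tau+sV^\tau}\,.
\label{ode}
\end{equation}
At $s=0$, the linearization around the solution $z=0$ is the Jacobi equation:
\[
f_0(\tau,0)=0\,,\qquad
\partial_zf_0(\tau,0)=\CA(\tau)\equiv
\begin{pmatrix}0&1\\-R(\tau)&0\end{pmatrix},
\]
where $R(\tau)$ is the curvature operator along $\gamma$. Differentiation of the
quotient in (\ref{ode}) gives
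\begin{equation}
|\partial_z^jf_0|\leq C\quad(j\leq3)\,,\qquad
|\partial_z^j\partial_s^kf_s|\leq C\epsilon(\tau)^k\quad(j\leq2,\ k=1,2)\,.
\label{fbounds}
\end{equation}
Below, $\|\cdot\|_q$ denotes the $L^q$ norm in the variable $\tau$.

\head{Lemma 1.} There are constants $t_0\geq1$, $r_1<r_0$ and $\epsilon_0$ such
that, for $t\geq t_0$ and $|s|\leq1$, Eq.\,(\ref{ode}) has exactly one solution
$z_s=(w_s,p_s)$ on $[0,t]$ with
\[
w_s(0)=w_s(t)=0\,,\qquad\|z_s\|_\infty\leq r_1\,.
\]
The corresponding orbit does not depend on the frame and is of class $C^1$ in
$(s,v)$. Moreover,
\begin{equation}
\|z_s\|_\infty\leq C\epsilon_0\,,\qquad\|z_s\|_2\leq C\CN\,,\qquad
\|z_1+z_{-1}\|_1\leq C\CN^2\,.
\label{zbounds}
\end{equation}

\medskip\noindent This is a quantitative form of Anosov's shadowing \cite{An}.
It is proven in Appendix A. We call $z_s$ the {\bf shadowing orbit} of $v$. Its
projection to $M$ has the same end points as $\gamma|_{[0,t]}$. Until the end of
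Sect.\,\ref{sec:fb}, we take $t\geq t_0$.

\section{Tangent flow and phase-space contraction}
\label{sec:tangent}

The linearization of Eq.\,(\ref{ode}) along the shadowing orbit has the
fundamental matrix $\Xi_s(\tau)$ given by
\[
\Xi_s'=\partial_zf_s(\tau,z_s(\tau))\,\Xi_s\,,\qquad\Xi_s(0)=1\,.
\]
Let $Y_s(\tau)=\partial w(\tau)/\partial p(0)$ be its upper right $m\times m$
block. For $s=0$, this is the Jacobi matrix of Sect.\,\ref{sec:flow}. The change
of $\ln\det Y_s(t)$ caused by the driving may be as large as $\epsilon_0t$, but
its part even in $s$ is of second order.

\head{Lemma 2.} For small enough $\epsilon_0$, one has $\det Y_s(t)>0$ and
\begin{equation}
\ln\frac{\det Y_1(t)\,\det Y_{-1}(t)}{(\det Y_0(t))^2}\ =\ O(1+\CN^2)\,.
\label{second}
\end{equation}

\medskip\noindent The proof is given in Appendix B.

The determinant of the whole matrix $\Xi_s$ can be computed to first order.
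Write $\mu=\varrho\,d\tau\,dz$ in the chart, with $\ln\varrho$ bounded, and let
$Z=X+sV=Z^\tau(\partial_\tau+f_s\cdot\partial_z)$. The divergence with respect
to $\mu$ vanishes for $X$. Hence, along the solutions of Eq.\,(\ref{ode}),
\[
s\,\dv V\ =\ \dv Z\ =\
Z^\tau\Big(\tr\partial_zf_s+\frac{d}{d\tau}\ln(\varrho Z^\tau)\Big).
\]
At the point $(\tau,z_s(\tau))$ we have
\[
\frac{\dv V}{Z^\tau}\ =\ (\dv V)(\phi_\tau v)+O(\epsilon|z_s|+\epsilon^2)\,.
\]
Liouville's formula and the bounds (\ref{zbounds}) then give for the
{\bf phase-space contraction} $-\ln\det\Xi_s(t)$ the relation
\begin{equation}
\ln\det\Xi_s(t)\ =\ s\int_0^t(\dv V)(\phi_\tau v)\,d\tau\ +\ O(1+\CN^2)\,.
\label{contr}
\end{equation}
Note also that $\det\Xi_0=1$, since $\CA$ is traceless.

\section{Relation between forward and backward Jacobians}
\label{sec:fb}

Fix $x\in M$. Assigning to $v\in S_xM$ the initial vector of its shadowing orbit
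defines a $C^1$ map $U_s:S_xM\to S_xM$. We call its oriented Jacobian $\CJ_s(v)$
with respect to $\sigma_x$ the {\bf forward Jacobian}.

To compute it, use the slope $p$ at $\tau=0$, $w=0$ as a coordinate on $S_xM$
around $v$. In this coordinate, $\sigma_x$ is proportional to
$(1+|p|^2)^{-n/2}dp$. The geodesic of length $t$ with a small initial slope $q$
ends at
\[
(\tau,w)\ =\ (t,\,Y_0(t)q)+O(|q|^2)\,,
\]
where the error may depend on $t$. Its shadowing orbit depends continuously on
$q$. It therefore lies in the chart of $v$, where it solves Eq.\,(\ref{ode})
with the initial value $(0,p(q))$ and ends over the same point. Differentiation
at $q=0$ gives $Y_s(t)\,\partial_qp=Y_0(t)$, so that
\begin{equation}
\CJ_s(v)\ =\ (1+|p_s(0)|^2)^{-n/2}\ \frac{\det Y_0(t)}{\det Y_s(t)}\ >\ 0\,.
\label{Jform}
\end{equation}
The map $U_s$ is homotopic to the identity $U_0$, so it has degree one. We
obtain

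\head{Proposition 1 (Jarzynski equality).} For every $x\in M$,
\begin{equation}
\int_{S_xM}\CJ_s\,d\sigma_x\ =\ 1\,.
\label{jarz}
\end{equation}

\medskip Let us now reverse the time. Set
\[
v^*=-\phi_tv\,,\qquad V^*=-\iota_*V\,.
\]
The map $v\mapsto v^*$ is an involution preserving $\mu$, and $[V^*]=[V]$. Since
$\iota_*X=-X$, an orbit of $X+sV$, flipped and run backwards, is an orbit of
$X+sV^*$. We denote by $\CJ_s^*$ the Jacobian constructed from $V^*$ and call
$\CJ_s^*(v^*)$ the {\bf backward Jacobian}.

The charts of $v$ and $v^*$ are related by $(\tau,w,p)\mapsto(t-\tau,w,-p)$. By
the uniqueness in Lemma 1, the shadowing orbit of $v^*$ for $V^*$ is the
reversal of that of $v$ for $V$. Its matrix $Y_s^*(t)$ is consequently minus the
upper right block of $\Xi_s(t)^{-1}$. Jacobi's identity for the minors of an
inverse matrix gives
\[
|\det Y_s^*(t)|\ =\ \frac{\det Y_s(t)}{\det\Xi_s(t)}\,.
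\]
The first factor in Eq.\,(\ref{Jform}) is bounded above and below. Using
Eq.\,(\ref{Jform}) for both Jacobians, together with Eq.\,(\ref{contr}), we
arrive at

\head{Proposition 2 (Fluctuation relation).}
\begin{equation}
\ln\frac{\CJ_s^*(v^*)}{\CJ_s(v)}\ =\
s\int_0^t(\dv V)(\phi_\tau v)\,d\tau\ +\ O(1+\CN^2)\,.
\label{FR}
\end{equation}

\section{Exponential estimate}
\label{sec:exp}

By Eq.\,(\ref{Jform}) and Lemma 2, $\ln(\CJ_1\CJ_{-1})=O(1+\CN^2)$. Adding this
to Eq.\,(\ref{FR}) with $s=1$ eliminates $\CJ_1$ and leaves
\begin{equation}
\exp\Big(\frac12\int_0^t(\dv V)(\phi_\tau v)\,d\tau-C\CN^2\Big)\ \leq\
C\,\sqrt{\CJ_{-1}(v)}\ \sqrt{\CJ_1^*(v^*)}\,.
\label{point}
\end{equation}
Let $F,G\geq0$ belong to $L^2(M)$. Proposition 1, applied to $V$ and to $V^*$,
and the invariance of $\mu$ under $v\mapsto v^*$ imply that
\[
\int F(\pi v)^2\,\CJ_{-1}(v)\,d\mu=\|F\|^2\,,\qquad
\int G(\pi\phi_tv)^2\,\CJ_1^*(v^*)\,d\mu=\|G\|^2\,,
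\]
where $\|\cdot\|$ is the norm of $L^2(M)$. Multiply (\ref{point}) by
$F(\pi v)G(\pi\phi_tv)$, integrate, and use the Cauchy-Schwarz inequality. For
$t\geq t_0$, this proves

\head{Proposition 3.} If $V$ satisfies (\ref{small}), then for all $t\geq0$
\begin{equation}
\int F(\gamma(0))\,G(\gamma(t))\,
\exp\int_0^t\Big(\frac12\,(\dv V)(\dot\gamma)-C[V]^2(\gamma)\Big)d\tau\ d\mu\
\leq\ C\,\|F\|\,\|G\|\,.
\end{equation}

\medskip\noindent For $t<t_0$ the exponent is bounded above, and the inequality
follows directly from Cauchy-Schwarz. Two choices of driving will be used.

\head{Example 4.} Gaussian thermostat

\noindent For a 1-form $\theta$ on $M$, let $V_\theta$ be the gradient of the
function $-\theta(v)/m$ along the fibers of $SM$. The flow of $X+V_\theta$
describes the motion in an external field at constant kinetic energy, see
\cite{Woj}. Linear functions on the unit $m$-sphere are eigenfunctions of its
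Laplacian with eigenvalue $-m$. Hence $(\dv V_\theta)(v)=\theta(v)$.

\head{Example 5.} Horizontal drift

\noindent For a vector field $E$ on $M$, let $E^H$ be its horizontal lift.
Parallel transport preserves the measures $\sigma_x$, so that
$\dv E^H=(\dv E)\circ\pi$.

\medskip By (H1), $[V_\theta]\leq C[\theta]$ and $[E^H]\leq C[E]$. The choice
$V=2(V_\theta+E^H)$ gives

\head{Corollary 1.} There are constants $\epsilon_1,C_1$ such that, whenever
$[\theta],[E]\leq\epsilon_1$ everywhere,
\begin{equation}
\int F(\gamma(0))\,G(\gamma(t))\,
\ee^{\int_0^t\left(\theta(\dot\gamma)+\dv E-C_1[\theta]^2-C_1[E]^2\right)d\tau}
\,d\mu\ \leq\ C\,\|F\|\,\|G\|\,.
\label{FK}
\end{equation}

\section{Gaussian bound}
\label{sec:gauss}

We shall take for $\theta$ the differential of a distance function, as in
Davies' method for heat kernels, and for $E$ the logarithmic gradient of a
ground state. Both have to be regularized first.

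\head{Lemma 3.} There is a Markov kernel $\CK$ on $M$ that maps each Lipschitz
function $\rho$ to a smooth function, with
\[
|\CK\rho-\rho|\leq C\,{\rm Lip}(\rho)\,,\qquad
[d\CK\rho]^2\leq C\,\CK|\nabla\rho|^2\,.
\]
If, in addition, $\rho$ is smooth and $\Delta\rho$ is bounded, then
$\Delta\CK\rho=\CK\Delta\rho$.

\medskip\noindent The kernel is constructed in Appendix C. We may now state the
main result.

\head{Proposition 4 (Gaussian bound).} Assume (H1)--(H3). For all Borel sets
$A,B\subset M$ of finite volume and all $t>0$,
\begin{equation}
\mu\{v:\ \pi v\in A,\ \pi\phi_tv\in B\}\ \leq\ C\sqrt{|A|\,|B|}\
\exp\Big(-c\,\lambda_0t-c\,\frac{d(A,B)^2}{t}\Big).
\label{main}
\end{equation}

\head{Proof.} Let $D=d(A,B)$. We may assume that $D\leq t$, since otherwise the
set on the left is empty. Put $\rho_1=\min(d(\cdot,A),D)$ and
$\theta=\eta\,d\CK\rho_1$, with $\eta\geq0$. By Lemma 3, $[\theta]\leq C\eta$.
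For a geodesic that goes from $A$ to $B$ in time $t$,
\[
\int_0^t\big(\theta(\dot\gamma)-C_1[\theta]^2\big)d\tau\ \geq\
\eta(D-C)-C\eta^2t\,.
\]
Take $\eta=c_1D/t\leq c_1$ with a small constant $c_1$. Then
$[\theta]\leq\epsilon_1$, and the right hand side is at least $cD^2/t-C$.

If $\lambda_0=0$, take $E=0$. Otherwise $M$ is non-compact and carries a
positive solution of $\Delta\psi=-\lambda_0\psi$, see Theorem 2.1 of
\cite{Sul87}. The Cheng-Yau gradient estimate \cite{CY} bounds
$|\nabla\ln\psi|$ in terms of $n$ and a lower bound on the Ricci curvature. The
function $\rho_2=-\ln\psi$ is thus Lipschitz, and
\[
\Delta\rho_2\ =\ \lambda_0+|\nabla\rho_2|^2\,.
\]
Put $E=\delta\,\nabla\CK\rho_2$. By Lemma 3, $[E]\leq C\delta$ and
\[
\dv E-C_1[E]^2\ \geq\ \delta\lambda_0+(\delta-C\delta^2)\,\CK|\nabla\rho_2|^2\,.
\]
For a small constant $\delta$, we have $[E]\leq\epsilon_1$ and the right hand
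side is at least $\delta\lambda_0$.

It remains to insert $\theta$ and $E$ into (\ref{FK}), with $F$ and $G$ the
indicator functions of $A$ and $B$. \hfill$\Box$

\head{Remark 1.} On an infinite cyclic cover of a closed negatively curved
manifold, the displacement obeys a non-degenerate central limit theorem
\cite{Rat}. The diffusive scaling in (\ref{main}) is therefore optimal.

\section{Special cases}
\label{sec:special}

\subsection{Volume growth and rate of escape}

Fix $o\in M$. Let $W(r)$ be the volume of the ball of radius $r$ around $o$, and
set
\[
h=\limsup_{r\to\infty}\frac{\ln W(r)}{r}\,,\qquad r_t=d(o,\pi\phi_tv)\,.
\]
The growth rate $h$ is finite by (H1). In this subsection, the constants
implicit in $O(\cdot)$ may depend on $M$.

\head{Corollary 2 (Rate of escape).} For $\mu$-almost every $v$:
\begin{itemize}
\item[(i)] $\limsup r_t/t\leq Ch$. In particular, $r_t=o(t)$ if the growth is
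subexponential.
\item[(ii)] If $W(r)=O(r^N)$ for some $N$, then $r_t=O(\sqrt{t\ln t})$.
\item[(iii)] If $\ln W(r)=O(r^\alpha)$ with $0<\alpha<1$, then
$r_t=O(t^{1/(2-\alpha)})$.
\item[(iv)] If $\lambda_0>0$, then $h>0$ and $\liminf r_t/t\geq c\lambda_0/h$.
\end{itemize}

\noindent{\bf Proof.}\ \ It is enough to consider integer times $k$ and vectors
based in a ball $A$ around $o$, of an arbitrary radius $r_A$. For integers
$j\geq2r_A$, the bound (\ref{main}) gives
\begin{equation}
\mu\{\pi v\in A,\ j\leq r_k<j+1\}\ \leq\ C_A\,W(j+1)^{1/2}\,\ee^{-cj^2/4k}\,,
\label{shell}
\end{equation}
and the set is empty for $j>k+r_A$. With a large enough constant $C_2$ and for
large $k$, the right hand side is at most $C_Ak^{-3}$ whenever
\[
j^2\ \geq\ C_2\,k\,\big(\ln W(j+1)+\ln k\big)\,.
\]
For large $k$, this condition holds for all $j$ between $j_k$ and $k+r_A$, where
\[
j_k=2C_2h'k\,,\qquad j_k=\sqrt{C_2(N+2)\,k\ln k}\,,\qquad
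j_k={\rm const.}\,k^{1/(2-\alpha)}
\]
in the cases (i), (ii) and (iii), respectively, and $h'>h$ is arbitrary. Summing
over $j$ and applying the Borel-Cantelli lemma proves these three statements.

For (iv), take for $B$ the ball of radius $c\lambda_0k/h'$ around $o$, with $c$
as in (\ref{main}). The bound is then at most $C_A\ee^{-c\lambda_0k/2}$ for
large $k$, which is summable. Hence $\liminf r_t/t\geq c\lambda_0/h'$ for all
$h'>h$. The speed cannot exceed one, so that $h>0$. \hfill$\Box$

\medskip Statement (ii) answers the question about the plane with handles. The
exceptional set in (i) is also small in the sense of dimension.

\head{Corollary 3.} If $h=0$ and $0<\ell\leq1$, the set of $v\in SM$ with
$\limsup r_t/t\geq\ell$ has Hausdorff dimension at most $2n-1-c\,\ell^2$.

\head{Proof.} By (H1), $\phi_k$ is $\ee^{Lk}$-Lipschitz for a constant $L$. For
a ball $A$ as above, choose a maximal $\ee^{-Lk}$-separated subset of
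$\{\pi v\in A,\ r_k\geq\ell k/2\}$. The balls of radius $\ee^{-Lk}/2$ around its
points are disjoint. They lie over a fixed larger ball, in the set where
$r_k\geq\ell k/2-1$. By (\ref{shell}) and $h=0$, their total measure is at most
$\ee^{-c\ell^2k}$ for large $k$, with a smaller constant $c$. Their number is
thus at most $C_A\ee^{((2n-1)L-c\ell^2)k}$. Every vector in question that is
based in $A$ belongs to one of the doubled balls for infinitely many $k$. This
gives the bound $2n-1-c\ell^2/L$. \hfill$\Box$

\subsection{Regular covers}

Let $M$ be a regular cover, with deck group $\Gamma$, of a closed manifold with
Anosov geodesic flow. Choose a bounded Borel fundamental domain $\CF\ni o$. For
$g\in\Gamma$, set $|g|=d(o,go)$ and
\[
P_k(g)\ =\ |\CF|^{-1}\,\mu\{\pi v\in\CF,\ \pi\phi_kv\in g\CF\}\,.
\]
This is the law of a $\Gamma$-valued cocycle over a measure-preserving map. By
subadditivity, the {\bf speed} and the {\bf entropy}
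\[
\ell=\lim_{k\to\infty}\frac1k\sum_gP_k(g)\,|g|\,,\qquad
\CS=-\lim_{k\to\infty}\frac1k\sum_gP_k(g)\ln P_k(g)
\]
exist. The bound (\ref{main}) gives
\[
-\ln P_k(g)\ \geq\ c\lambda_0k+\frac ck\,\big(|g|-2\,{\rm diam}\,\CF\big)_+^2-C\,,
\]
and Jensen's inequality yields $\CS\geq c(\lambda_0+\ell^2)$. In the other
direction, we use Guivarc'h's argument \cite{Gui}. For $h'>h$ the weights
$\ee^{-h'|g|}$ are summable. Positivity of the relative entropy of $P_k$ with
respect to the normalized weights gives $\CS\leq h'\ell$. We obtain the
counterpart of the results of \cite{Var,Kaim}:

\head{Corollary 4 (Speed and entropy).}
\[
c\,(\lambda_0+\ell^2)\ \leq\ \CS\ \leq\ h\,\ell\,.
\]
In particular, the speed is positive if and only if the entropy is.

\subsection{Closed manifolds}

Let $M$ be closed and let $\theta$ be a 1-form, not necessarily closed, with
$[\theta]\leq1$. Apply (\ref{FK}) with $F=G=1$, $E=0$ and the forms
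$\pm\eta\theta$, where $\eta=c_1r/t$ and $0<r\leq t$. Markov's inequality gives

\head{Corollary 5.} For all $r,t>0$,
\[
\frac1{|M|}\ \mu\Big\{\,\Big|\int_0^t\theta(\dot\gamma)\,d\tau\Big|\geq r\Big\}
\ \leq\ C\,\ee^{-cr^2/t}\,.
\]

\medskip\noindent For $r>t$ the set is empty. On a fixed manifold, an estimate
of this kind follows from the thermodynamic formalism. The point here is that
the constants do not depend on the volume, the topology or the mixing rate
of $M$.

\section{Conclusions}
\label{sec:concl}

The Varopoulos-Carne bound holds for uniformly hyperbolic geodesic flows, with
no Markov structure and no relation to the Laplacian behind it. Hyperbolicity
was used only to shadow geodesics by driven orbits and to control the tangent
flow to second order. The rest followed from the normalization of the forward
and backward Jacobians. As consequences, we obtained for typical geodesics the
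escape rates familiar from the Brownian motion and, on regular covers, the
equivalence of positive speed and positive entropy.

The constant $c$ is not optimized, and the statements on individual geodesics
concern almost every starting point. We have proven neither a lower bound nor
the polynomial on-diagonal factor that is expected, for instance, on nilpotent
covers. The argument also requires smoothness, so that it does not apply as it
stands to dispersing billiards.

\appendix
\renewcommand{\thesection}{Appendix \Alph{section}}
\renewcommand{\theequation}{\Alph{section}.\arabic{equation}}

\section{}

\noindent{\bf Proof of Lemma 1.}\ \ We first solve the linear problem
\begin{equation}
z'=\CA z+\xi\,,\qquad w(0)=w(t)=0\,.
\label{lin}
\end{equation}
Let $\Xi(\tau,\sigma)$ be the propagator of $z'=\CA z$. Let $E^+(\sigma)$ and
$E^-(\sigma)$ be the $m$-dimensional spaces of values at $\sigma$ of its
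solutions with $w(0)=0$ and with $w(t)=0$, respectively. Apply (H3) to $\gamma$
and to its reversal. For $\sigma,\tau\in[0,t]$, it shows that
$\Xi(\tau,\sigma)$ has norm at most $C_0\ee^{-a|\tau-\sigma|}$ on $E^+(\sigma)$
if $\tau\leq\sigma$, and on $E^-(\sigma)$ if $\tau\geq\sigma$.

Choose $L\geq1$ with $C_0\ee^{-aL}\leq1/2$, and set $t_0=2L$. Let
$\xi^\pm\in E^\pm(\sigma)$ be unit vectors. If $\sigma+L\leq t$, their images at
time $\sigma+L$ have norms at least $2$ and at most $1/2$, respectively. Since
$\CA$ is bounded, $|\xi^+-\xi^-|\geq\ee^{-CL}$. If $\sigma+L>t$, then
$\sigma-L\geq0$, and the same argument applies backwards. The two spaces are
therefore complementary, with uniformly bounded projections $\Pi^\pm(\sigma)$.

It follows that the unique solution of (\ref{lin}) is
\[
(\CG\xi)(\tau)=\int_0^\tau\Xi(\tau,\sigma)\Pi^-(\sigma)\xi(\sigma)\,d\sigma
-\int_\tau^t\Xi(\tau,\sigma)\Pi^+(\sigma)\xi(\sigma)\,d\sigma\,.
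\]
Its kernel is bounded by $C\ee^{-a|\tau-\sigma|}$. Hence $\CG$ is bounded on
$L^1$, $L^2$ and $L^\infty$, uniformly in $t\geq t_0$.

The nonlinear problem reads $z=\CG\,n_s(z)$, where
$n_s(z)=f_s(\tau,z)-\CA z$. By (\ref{fbounds}),
\[
|n_s(z)|\leq C(|z|^2+\epsilon)\,,\qquad|\partial_zn_s(z)|\leq C(|z|+\epsilon)\,.
\]
Choose first $r_1$ and then $\epsilon_0$ small. The map $z\mapsto\CG n_s(z)$ is
then a contraction of the ball $\|z\|_\infty\leq r_1$ into its interior. Its
fixed point satisfies
$\|z_s\|_q\leq\frac12\|z_s\|_q+C\|\epsilon\|_q$ for $q=2,\infty$. This gives the
first two bounds in (\ref{zbounds}). Taylor's formula and (\ref{fbounds}) give
\[
n_s(z)\ =\ s\,\partial_sf_s(\tau,0)|_{s=0}+O(|z|^2+\epsilon^2)\,.
\]
The first term cancels in $n_1(z_1)+n_{-1}(z_{-1})$, which therefore has $L^1$
norm at most $C\CN^2$. This is the third bound.

A change of frame rotates $z$, so that the orbit is independent of the frame by
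uniqueness. Locally, the frame may be chosen to depend smoothly on $v$. The
contraction then depends smoothly on $(s,v)$, and so does its fixed point.
\hfill$\Box$

\section{}

\noindent{\bf Proof of Lemma 2.}\ \ Write
$\partial_zf_s(\tau,z_s)=\CA+\CB_s$. By (\ref{fbounds}),
\[
\CB_s\ =\ \partial_z^2f_0(\tau,0)\,z_s
+s\,\partial_z\partial_sf_s(\tau,0)|_{s=0}+O(|z_s|^2+\epsilon^2)\,.
\]
Together with (\ref{zbounds}), this implies that
\begin{equation}
\|\CB_s\|_\infty\leq C\epsilon_0\,,\qquad\|\CB_s\|_2\leq C\CN\,,\qquad
\|\CB_1+\CB_{-1}\|_1\leq C\CN^2\,.
\label{Bbounds}
\end{equation}

Let $Q_s$ be the lower right block of $\Xi_s$, so that $Q_0=Y_0'$. Wherever
$Y_s$ is invertible, set $S_s=Q_sY_s^{-1}$ and $D_s=S_s-S_0$. By (H3) and
(\ref{ric0}), the matrices $Y_0(1)^{\pm1}$ are bounded, and
\begin{equation}
|T(\sigma,\tau)|\leq C\ee^{-a(\tau-\sigma)}\quad{\rm for}\quad
T(\sigma,\tau)=Y_0(\sigma)Y_0(\tau)^{-1},\quad1\leq\sigma\leq\tau\,.
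\label{T}
\end{equation}
Gronwall's inequality gives $\Xi_s(1)=\Xi_0(1)+O(\epsilon_0)$. For small
$\epsilon_0$, it follows that $\det Y_s(1)>0$, $\ln\det Y_s(1)=O(1)$ and
$|D_s(1)|\leq C\epsilon_0$.

For a matrix $\CB$ with the blocks $b_{ij}$, put
\[
\Lambda(\CB,S)\ =\ b_{21}+b_{22}S-Sb_{11}-Sb_{12}S\,,\qquad
\omega(\CB,S)\ =\ \tr(b_{11}+b_{12}S)\,.
\]
Both expressions are linear in $\CB$. The equation for $\Xi_s$ gives
\begin{gather}
D_s'\ =\ -S_0D_s-D_sS_0-D_s^2+\Lambda(\CB_s,S_s)\,,\nonumber\\
(\ln\det Y_s-\ln\det Y_0)'\ =\ \tr D_s+\omega(\CB_s,S_s)\,.
\label{logdet}
\end{gather}
The second equation shows that $\det Y_s$ stays positive as long as $D_s$ stays
bounded. Since $S_0$ is symmetric and $\partial_\tau T=-TS_0(\tau)$, the first
one integrates to
\begin{equation}
D_s(\tau)=T(1,\tau)^TD_s(1)\,T(1,\tau)
+\int_1^\tau T(\sigma,\tau)^T\big(\Lambda(\CB_s,S_s)-D_s^2\big)(\sigma)\,
T(\sigma,\tau)\,d\sigma\,.
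\label{duh}
\end{equation}

From now on, the norms are taken over $[1,t]$, where $S_0$ is bounded. On any
initial interval on which $|D_s|\leq1$, the relations (\ref{Bbounds}), (\ref{T})
and (\ref{duh}) give
\[
\sup|D_s|\ \leq\ C\epsilon_0+C\sup|D_s|^2\,.
\]
By continuity, for small $\epsilon_0$ the matrix $D_s$ exists on all of $[1,t]$
and $\|D_s\|_\infty\leq C\epsilon_0$. In particular, $\det Y_s(t)>0$. Young's
inequality applied to Eq.\,(\ref{duh}) gives
$\|D_s\|_2\leq C(1+\CN)+C\epsilon_0\|D_s\|_2$, whence
\[
\|D_s\|_2\ \leq\ C(1+\CN)\,.
\]

Now add the two equations (\ref{duh}) with $s=\pm1$. The sum of the middle
factors under the integral equals
\[
\Lambda(\CB_1+\CB_{-1},S_0)
+\sum_{s=\pm1}O\big(|\CB_s||D_s|+|D_s|^2\big)\,,
\]
and has $L^1$ norm at most $C(1+\CN^2)$. By (\ref{T}), the same bound holds for
$\|D_1+D_{-1}\|_1$. It holds also for the $L^1$ norm of
\[
\omega(\CB_1,S_1)+\omega(\CB_{-1},S_{-1})\ =\
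\omega(\CB_1+\CB_{-1},S_0)+\sum_{s=\pm1}O(|\CB_s||D_s|)\,.
\]
Integrating the sum of the equations (\ref{logdet}) with $s=\pm1$ over $[1,t]$
gives Eq.\,(\ref{second}). \hfill$\Box$

\section{}

\noindent{\bf Proof of Lemma 3.}\ \ Let ${\rm Ric}\geq-k$ with $k\geq0$, and let
$H_\sigma=\ee^{\sigma\Delta}$ be the heat semigroup, which is conservative.
With $\kappa=2k+1$, define
\[
\CK\ =\ \kappa\int_1^\infty\ee^{-\kappa(\sigma-1)}H_\sigma\,d\sigma\,.
\]
By the Laplacian comparison theorem, the mean displacement of the Brownian
motion at time $\sigma$ is at most $C(1+\sigma)$. This gives the bound on
$\CK\rho-\rho$.

For the derivatives, we use three standard estimates.
\begin{itemize}
\item The gradient bound
$|\nabla H_\sigma\rho|^2\leq\ee^{2k\sigma}H_\sigma|\nabla\rho|^2$, see
\cite{Bak}.
\item The interior Schauder estimate \cite{Fried}. The form
$\alpha_\sigma=dH_\sigma\rho$ solves
$\partial_\sigma\alpha=\nabla^j\nabla_j\alpha-{\rm Ric}\,\alpha$. In normal
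coordinates on balls of a fixed radius in the universal cover, this parabolic
system has coefficients with bounded derivatives. Hence, for $\sigma\geq1$,
\[
[\alpha_\sigma](x)\ \leq\
C\sup\big\{|\alpha_\tau(y)|:\ d(x,y)\leq2,\ \sigma-\tfrac12\leq\tau\leq\sigma\big\}.
\]
\item The Li-Yau Harnack inequality \cite{LY}. For the same $y$ and $\tau$, and
for bounded $f\geq0$, it gives $H_\tau f(y)\leq C\,H_{\sigma+1}f(x)$.
\end{itemize}
Together they show that
$[dH_\sigma\rho]^2\leq C\ee^{2k\sigma}H_{\sigma+1}|\nabla\rho|^2$ for
$\sigma\geq1$. The higher derivatives obey bounds of the same kind, so that
$\CK\rho$ is smooth. By the Cauchy-Schwarz inequality,
\[
[d\CK\rho]^2\ \leq\ C\int_1^\infty\ee^{(2k-\kappa)\sigma}d\sigma
\int_1^\infty\ee^{-\kappa\sigma}H_{\sigma+1}|\nabla\rho|^2\,d\sigma\ \leq\
C\,\CK|\nabla\rho|^2\,.
\]

Finally, if $\rho$ is smooth with bounded gradient and Laplacian, It\^o's
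formula gives $H_\sigma\rho-\rho=\int_0^\sigma H_\tau\Delta\rho\,d\tau$. Hence
$\Delta H_\sigma\rho=\partial_\sigma H_\sigma\rho=H_\sigma\Delta\rho$, and the
same commutation holds for $\CK$. \hfill$\Box$

\end{document}
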